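\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Orthogonal pairs of exponentials]{Orthogonal pairs of exponentials and the repeated distance problem of Erd\H os}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine asymptotically the largest number of orthogonal pairs among $n$ exponentials on a ball in $\R^d$, $d\ge2$. It is $\frac{p-1}{2p}n^2+O(n^{5/3})$, where $p=\lceil d/2\rceil$. In particular it is $O(n^{5/3})$ for the disc. In odd dimensions the second term is $n^{1+o(1)}$. The proof rests on a uniform bound for the solutions of a polynomial equation in zeros of a Bessel function.
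\end{abstract}

\maketitle

\section*{Introduction and statement of results}

\subsection*{Orthogonal pairs}
Let $B_d$ be the unit ball in $\R^d$, $d\ge2$, and write $e_\lambda(x)=e^{2\pi i x\cdot\lambda}$. Iosevich, Katz and Pedersen \cite{IKP} used the distinct distance problem to show that no set of exponentials is an orthogonal basis of $L^2(B_d)$. Much more is expected to be true.

\begin{conjecture}[Fuglede \cite{Fug1}, \cite{Fug2}]
At most $d+1$ exponentials can be mutually orthogonal in $L^2(B_d)$.
\end{conjecture}

Orthogonal sets are known to be finite (\cite{Fug2}, \cite{IoRu}). For the disc, the number of their frequencies in $[-R,R]^2$ was shown to be $O(R^{2/3})$ in \cite{IoKo} and $O(R^{3/5+\epsilon})$ in \cite{Zak}. Recently Binyamini, Kiro, Kozma and Pila \cite{BKKP} obtained $O(R^\epsilon)$ in every dimension, and a power of $\log R$ in odd dimensions.

All of these results assume that every pair is orthogonal. We consider arbitrary sets of exponentials and ask how many of the pairs can be orthogonal. Let $f_d(n)$ be the maximum, over all $n$-point sets $\Lambda\subset\R^d$, of the number of pairs $\{\lambda,\mu\}\subset\Lambda$ with $e_\lambda\perp e_\mu$ in $L^2(B_d)$. An affine image of $B_d$ gives the same function.

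\begin{theorem}\label{main}
Let $d\ge2$ and $p=\lceil d/2\rceil$, and write
\[
f_d(n)=\frac{p-1}{2p}\,n^2+E_d(n).
\]
Then, for all large $n$ and every $\epsilon>0$,
\begin{align*}
c_d\,n\le E_d(n)&\le C_{d,\epsilon}\,n^{1+\epsilon}&&\text{if $d$ is odd},\\
c_d\,n\le E_d(n)&\le C_d\,n^{5/3}&&\text{if $d$ is even},
\end{align*}
where $c_d>0$. In particular $f_2(n)=O(n^{5/3})$ and $f_3(n)=\frac14n^2+n^{1+o(1)}$.
\end{theorem}

Since $f_d(n)<\binom n2$ for large $n$, the theorem contains the results quoted above.

\begin{corollary}
The size of an orthogonal set of exponentials on an affine image of $B_d$ is bounded in terms of $d$ alone.
\end{corollary}

Theorem \ref{main} says considerably more than the Corollary. A bound $C$ for orthogonal sets shows only, by Tur\'an's theorem, that the proportion of orthogonal pairs is at most about $1-1/C$. To find the true proportion we have to classify the pairs of large families that are orthogonal to each other, with no assumption inside either family. This is done in Theorem \ref{structure}.

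Our main tool is the following arithmetic result. Let $\cZ$ be the set of positive zeros of the Bessel function $J_{d/2}$. Call a family of points of $\cZ^k$ \emph{non-repeating} if no number occurs twice in the list of all coordinates of all its members.

\begin{theorem}\label{arith}
Let $\Phi$ be a non-zero real polynomial of degree at most $D$ in $k$ variables, and let $H>0$. Every non-repeating family of points $x\in\cZ^k$ with
\[
\Phi(x)=0,\qquad \max_i x_i-\min_i x_i\le H\le\min_i x_i
\]
has at most $C(d,k,D)$ members.
\end{theorem}

\begin{remark}
The closest earlier result is \cite[Theorem 1.2]{BKKP}. It needs no inequalities between the coordinates, and gives $O(R^\epsilon)$ solutions of size at most $R$. We need a bound independent of $R$, since our point sets have arbitrary diameter. Our constants are ineffective, and we do not prove Fuglede's bound $d+1$. We also do not determine the order of $E_d(n)$ for even $d$. For even $d\ge4$ it is at least $cn^{4/3}$, by Proposition \ref{lower}. For $d=2$ it is at least the maximum number of unit distances among $n$ points in the plane.
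\end{remark}

Theorem \ref{main} counts the pairs of points whose distance lies in $\cZ$. For a single distance and $d\ge4$, Erd\H os \cite{Erd} proved that the answer is $(\frac{p-1}{2p}+o(1))n^2$ with $p=\lfloor d/2\rfloor$, and Erd\H os and Pach \cite{ErPa} estimated the error. Thus allowing infinitely many Bessel distances merely turns the floor into a ceiling. This cannot be read off from the nearly arithmetic spacing of $\cZ$, since $n$ points in the plane can determine about $n^2/3$ odd integer distances \cite{Pie}. On a cube, of course, all $\binom n2$ pairs can be orthogonal.

The plan is as follows. The zeros are described to all orders by McMahon's series, which has rational coefficients. For zeros of polynomially comparable size, an auxiliary polynomial in the manner of Runge turns many solutions of $\Phi=0$ into an identity between power series, and theorems of Ax--Schanuel type forbid such identities. Zeros of very different sizes are handled by a transcendence measure for $\pi$. This gives Theorem \ref{arith}. We then show that an extremal point set consists essentially of $p$ parts, each lying on a few curves or surfaces, and we apply the arithmetic results again inside each part.

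The theorem of \cite{IKP} has also been extended in other directions, which we do not use. Lev and Matolcsi \cite{LeMa} proved that every spectral convex body tiles. Wan \cite{Wan} and Ortega-Cerd\`a \cite{Ort} proved that the ball has no Riesz basis of exponentials.

\section*{Orthogonality}

Put $\nu=d/2$ and $\cZ=\{j_1<j_2<\cdots\}$; note that $j_1>2$. Implied constants may always depend on $d$. We say that $a,b\in\R^d$ are \emph{joined} if $|a-b|\in\cZ$. Since $\widehat\chi_{B_d}(\xi)=|\xi|^{-\nu}J_\nu(2\pi|\xi|)$, we have $e_\lambda\perp e_\mu$ exactly when $2\pi\lambda$ and $2\pi\mu$ are joined. So $f_d(n)$ is the largest number of edges in the graph of joined pairs on $n$ points.

\begin{proposition}\label{lower}
For large $n$ we have $E_d(n)\ge c_dn$. If $d\ge4$ is even, then $E_d(n)\ge c_dn^{4/3}$.
\end{proposition}

\begin{proof}
We adapt Lenz's construction (see \cite{Erd}). Take $\lfloor d/2\rfloor$ circles of radius $j_1/\sqrt2$, centred at the origin, in mutually orthogonal planes. If $d$ is odd, take also the points of the remaining axis at heights $(j_l^2-j_1^2/2)^{1/2}$, $l\ge1$. This gives $p$ sets, and points from different sets are joined. Choosing $n/p+O(1)$ points from each yields $\frac{p-1}{2p}n^2-O(1)$ edges. If the points of the first circle are grouped into inscribed squares, we gain another $n/p-O(1)$ edges.

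For even $d\ge4$, use $p-2$ circles, the axis, and one two-dimensional sphere of radius $j_1/\sqrt2$. Such a sphere contains $N$ points with $cN^{4/3}$ pairs at distance $j_1$, by \cite{EHP}.
\end{proof}

We next recall the fine structure of $\cZ$; see \cite[\S\S10.18, 10.21]{NIST}. The function $\frac{\pi x}2(J_\nu^2+Y_\nu^2)(x)$ has an asymptotic series
\[
w(x)=1+\frac{4\nu^2-1}{8x^2}+\cdots\in\Q[[x^{-2}]],
\]
which terminates when $d$ is odd. Bessel's equation shows that $v=w$ satisfies
\begin{equation}\label{ode}
2v\frac{\dd^2v}{\dd x^2}-\Big(\frac{\dd v}{\dd x}\Big)^2+4\Big(1-\frac{\nu^2-1/4}{x^2}\Big)v^2=4 .
\end{equation}
Inverting the series of the phase function, whose derivative is $1/w$, gives McMahon's series $\Psi(\theta)\in\theta+\theta^{-1}\Q[[\theta^{-1}]]$. It satisfies $\Psi'=w(\Psi)$, and
\begin{equation}\label{mcmahon}
j_n\sim\Psi(\vartheta_n),\qquad \vartheta_n=\frac\pi4(4n+d-1),
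\end{equation}
is an asymptotic expansion to all orders. We call $\vartheta_n$ the \emph{phase} of $j_n$.

Let $F$ be a field of characteristic zero. Two non-constant series $\theta,x\in F[[z]]$ form a \emph{Bessel pair} if $v=x'/\theta'$ satisfies \eqref{ode}, with $\dd/\dd x=(1/x')\,\dd/\dd z$, and if moreover $v=w(x)$ when $d$ is odd. In our applications $x$ will be the Taylor expansion of $\Psi(\theta(z))$.

The next statement belongs to the circle of ideas of \cite{BKKP}. For even $d$ we deduce it from their work. For odd $d$ we use the method of differential forms of Ax \cite{Ax} and Rosenlicht \cite{Ros}.

\begin{proposition}\label{functional}
Let $(\theta_i,x_i)$, $1\le i\le k$, be Bessel pairs. Suppose that each $\theta_i$ is algebraic over $F(z)$ and that $x_i\ne\pm x_l$ for $i\ne l$. Then $x_1,\dots,x_k$ are algebraically independent over $F$.
\end{proposition}

\begin{proof}
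A counterexample involves only countably many elements of $F$, so we may assume $F=\C$. We work in the field $\mathcal P$ of formal Puiseux series in $z$. It is algebraically closed, and its field of constants is $\C$.

\emph{Even $d$.} We use the following case of \cite[Theorem 1.4]{BKKP}. In a differential field with constants $\C$, let $x_1,\dots,x_k$ be non-constant with $x_i\ne\pm x_l$ for $i\neq l$. Let $W_i$ be a fundamental matrix, with respect to $x_i$, of Bessel's equation of order $\nu\notin\frac12+\Z$. Let $t_1,\dots,t_s$ be linearly independent over $\Q$ modulo $\C$, and let $\tau_l'/\tau_l=t_l'$. Then
\[
\trdeg_\C\C(t_1,\dots,t_s,\tau_1,\dots,\tau_s,x_1,\dots,x_k,W_1,\dots,W_k)\ge s+3k+1 .
\]

Put $t_i=\sqrt{-1}\,(\theta_i-\theta_i(0))$, $\tau_i=\exp t_i$ and $v_i=x_i'/\theta_i'$. Renumber so that $t_1,\dots,t_s$ is a basis of the $\Q$-span of the $t_i$. By \eqref{ode}, the two functions $(v_i/x_i)^{1/2}\tau_i^{\pm1}$ solve Bessel's equation with respect to $x_i$. The entries of the resulting $W_i$ are algebraic over $\C(x_i,v_i,\dd v_i/\dd x_i,\tau_1,\dots,\tau_s)$. Hence the transcendence degree above is at most $1+s+2k+\trdeg_\C\C(x_1,\dots,x_k)$, and the assertion follows.

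\emph{Odd $d$.} Now $w$ is a non-constant rational function whose only pole is $0$. Its zeros $\rho$ are simple by \eqref{ode}, so
\begin{equation}\label{partial}
\frac1{w(x)}=1+\sum_\rho\frac{r_\rho}{x-\rho},\qquad r_\rho\ne0 .
\end{equation}
Let $F_0\subset\mathcal P$ be the algebraic closure of $\C(z)$. Suppose, after discarding some pairs, that $x_1,\dots,x_k$ is a minimal algebraically dependent set over $F_0$. If $k=1$, then $\dd\theta_1=\dd x_1/w(x_1)$ on a compact Riemann surface. This is impossible, because the right side has a non-zero residue wherever $x_1=\rho$.

Let $k\ge2$, and work in the module of differentials $\Omega_{\mathcal P/F_0}$. Up to a factor there is exactly one linear relation among the $\dd x_i$, and all its coefficients are non-zero. The operator $L(g\,\dd h)=g'\,\dd h+g\,\dd(h')$ sends $\omega_i=\dd x_i/w(x_i)$ to $\dd(\theta_i')=0$. Write the relation as $\sum c_i\omega_i=0$ with $c_1=1$. Applying $L$ gives $\sum_{i\ge2}c_i'\omega_i=0$, so all $c_i$ lie in $\C$.

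By \cite[Proposition 4]{Ros}, if $\dd h$ is a linear combination over $F_0$ of forms $\dd g/g$, then $\dd h=0$. So \eqref{partial} gives $\sum c_i\,\dd x_i=0$. Comparing the two relations, we get $w(x_1)=w(x_2)$. By minimality $k=2$, and then $x_2=\beta x_1+\gamma$ with $\beta\in\C^*$ and $\gamma\in F_0$. As $x_1$ is transcendental over $F_0$, we have $w(\beta X+\gamma)=w(X)$ identically. The pole gives $\gamma=0$, and the coefficient of $X^{-2}$ gives $\beta^2=1$. Thus $x_2=\pm x_1$, a contradiction.
\end{proof}

In particular, for distinct $h_1,\dots,h_k\in F$,
\begin{equation}\label{shifts}
\text{the series $\Psi(\theta+h_i)\in F((\theta^{-1}))$ are algebraically independent over $F$.}
\end{equation}
Indeed, a relation would persist after replacing $\theta$ by $\theta+z$ and expanding in $z$. This contradicts Proposition \ref{functional} over the field $F((\theta^{-1}))$.

\section*{Proof of Theorem \ref{arith}}

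We begin with zeros of comparable size.

\begin{proposition}\label{comparable}
Given $k$, $D$ and $C$, there is a $T$ with the following property. For any $R\ge2$, no non-zero real polynomial of degree at most $D$ vanishes on a non-repeating family of $T$ points of $(\cZ\cap[R,R^C])^k$.
\end{proposition}

\begin{proof}
Suppose that for every $T$ there are a number $R_T$, a family $\cB_T$ and a polynomial $\Phi_T$ violating the statement. Then $R_T\to\infty$. Normalize $\Phi_T$ so that its largest coefficient has modulus $1$.

\emph{Step 1: a limit field.} Fix a non-principal ultrafilter on the positive integers. For a real sequence $u=(u_T)$, put
\[
\|u\|=2^{\,\lim\log|u_T|/\log R_T},
\]
the limit being taken along the ultrafilter. The sequences with $\|u\|<\infty$, modulo those with $\|u\|=0$, form a field (A.~Robinson's asymptotic field). On it $\|\cdot\|$ is a non-archimedean absolute value that is trivial on $\R$. Let $K$ be a complete, algebraically closed extension.

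The ultraproduct $\cB$ of the sets $\cB_T$ is uncountable. Each $b\in\cB$ gives a point $x(b)\in K^k$, and the corresponding phases give a point $\theta(b)\in K^k$. We have $2\le\|\theta_i(b)\|\le2^C$, so $\Psi$ converges at $\theta_i(b)$, and \eqref{mcmahon} becomes an equality:
\[
x_i(b)=\Psi(\theta_i(b)).
\]
The $\Phi_T$ give a non-zero polynomial $\Phi$ over $K$ that vanishes at every $x(b)$. Distinct zeros are uniformly separated, and so are distinct phases. Hence $x_i(b)\ne\pm x_l(b)$ for $i\ne l$, and $\theta_i(b)\ne\theta_i(b')$ for $b\ne b'$.

\emph{Step 2: an auxiliary polynomial.} Let $t_1,\dots,t_s$ be the coordinates of finitely many points $\theta(b)$. Let $\fp$ be the kernel of the homomorphism $S=\Q[[Y_1,\dots,Y_s]]\to K$ given by $Y_i\mapsto1/t_i$, and let $\delta$ be the Krull dimension of $S/\fp$. We claim that
\begin{equation}\label{runge}
\trdeg_\Q\Q(t_1,\dots,t_s)\le\delta+1 .
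\end{equation}

Suppose instead that $t_1,\dots,t_{\delta+2}$ are algebraically independent. Let $\mathfrak m$ be the maximal ideal of $S$, and fix an integer $q>C(\delta+2)$. By the Hilbert--Samuel theorem, $S/(\fp+\mathfrak m^{qL})$ has dimension $O(L^\delta)$ over $\Q$ as $L\to\infty$. There are at least $L^{\delta+1}/(\delta+1)!$ monomials of degree $L$ in $Y_1,\dots,Y_{\delta+2}$. So for some $L$ there is a non-zero homogeneous $P\in\Z[Y_1,\dots,Y_{\delta+2}]$ of degree $L$ in $\fp+\mathfrak m^{qL}$. Its value $u=P(1/t_1,\dots,1/t_{\delta+2})$ satisfies $\|u\|\le2^{-qL}$.

Phases are integer multiples of $\pi/4$. By homogeneity, $(\pi/4)^Lu$ is represented by a sequence of rational numbers with denominators $O(R_T^{C(\delta+2)L})$. Since $u\ne0$, this forces $\|u\|\ge2^{-C(\delta+2)L}$. The contradiction proves \eqref{runge}.

\emph{Step 3: the variety of phases.} Let $V\subset K^k$ be minimal among the Zariski closed sets that contain $\theta(b)$ for uncountably many $b$, and discard all other $b$. Then $V$ is irreducible, of some dimension $r\ge1$, and no coordinate is constant on $V$. A polynomial that does not vanish on $V$ vanishes at only countably many $\theta(b)$.

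The polynomials of bounded degree that vanish at all $\theta(b)$ are the solutions of a linear system, and finitely many of its equations suffice. The same holds for the points $x(b)$. By Cramer's rule there is thus a finite set $\cB_0\subset\cB$ with two properties. First, the ideal of $V$ has generators with coefficients in the ring $\mathcal O=\Z[\theta_i(b):b\in\cB_0,\ i\le k]$. Second, $\Phi$ may be replaced by a non-zero polynomial with coefficients in $\Z[x_i(b):b\in\cB_0,\ i\le k]$.

After renumbering the coordinates, choose $g_1,\dots,g_{k-r}$ among these generators so that their Jacobian determinant $J$ in $X_{r+1},\dots,X_k$ is not identically zero on $V$. Again by Cramer's rule, there are polynomial vector fields
\[
\xi_l=J\frac{\partial}{\partial X_l}+\sum_{i>r}a_{li}\frac{\partial}{\partial X_i},\qquad 1\le l\le r,
\]
defined over $\mathcal O$, that annihilate $g_1,\dots,g_{k-r}$. Where $J\neq0$, the variety $V$ is smooth with local coordinates $X_1,\dots,X_r$, and the $\xi_l$ span its tangent space.

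\emph{Step 4: one more equation at each point.} Fix $b$ with $J(\theta(b))\ne0$, and put
\[
h(X)=\Phi(\Psi(X_1),\dots,\Psi(X_k)).
\]
Then $h(\theta(b))=0$. We claim that $h|_V$ does not vanish to infinite order at $\theta(b)$. To see this, substitute $X_l=\theta_l(b)+\beta_lz$ for $l\le r$, with $\beta\in K^r$ general. We obtain a formal curve in $V$ whose coordinates $\theta_i(z)\in K[[z]]$ are algebraic and non-constant. Proposition \ref{functional} applies to the pairs $(\theta_i(z),\Psi(\theta_i(z)))$, so $h$ is non-zero along this curve.

Take a shortest word such that $\xi_{l_1}\xi_{l_2}\cdots\xi_{l_e}h$ is non-zero at $\theta(b)$. Then $e\ge1$. Put $g_0=\xi_{l_2}\cdots\xi_{l_e}h$. The $k-r+1$ functions $g_0,g_1,\dots,g_{k-r}$ vanish at $\theta(b)$ and have linearly independent gradients there. After multiplication by a monomial, each is given by a power series over $\Q$ in the $1/X_i$ and the numbers $1/\theta_i(b')$, $b'\in\cB_0$.

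\emph{Step 5: comparing dimensions.} Choose $b_1,\dots,b_N\in\cB\setminus\cB_0$ in turn, so that $J(\theta(b_l))\ne0$ and the first $r$ coordinates of $\theta(b_l)$ are algebraically independent over $\Q(\theta(b_1),\dots,\theta(b_{l-1}))$. Each choice excludes only countably many $b$.

Apply Step 2 to the $s=k(|\cB_0|+N)$ coordinates coming from $\cB_0$ and $b_1,\dots,b_N$. Their transcendence degree is at least $Nr$. By Step 4, $\fp$ contains $N(k-r+1)$ series whose gradients at $(1/t_1,\dots,1/t_s)$ are linearly independent over $K$. Here we use that the series attached to $b_l$ involve only the variables of $b_l$ and of $\cB_0$. These series are therefore linearly independent in $\fp S_\fp/\fp^2S_\fp$. Since $S_\fp$ is a regular local ring, $\fp$ has height at least $N(k-r+1)$. Thus $\delta\le k|\cB_0|+N(r-1)$, and \eqref{runge} gives
\[
Nr\le k|\cB_0|+N(r-1)+1 .
\]
This is false for large $N$.
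\end{proof}

We turn to zeros of very different sizes. We need Mahler's transcendence measure \cite{Mah}: for each $D$ there is a $c$ such that $|Q(\pi)|\ge h^{-c}$ whenever $Q\in\Z[X]$ is non-zero, has degree at most $D$, and has coefficients bounded by $h\ge2$.

\begin{proposition}\label{separated}
Let $P$ be a non-zero integer polynomial in $s$ blocks of $k$ variables. There is a $C\ge2$ with the following property. Suppose that $H\ge2$, $R_1\ge H^C$, and $R_{l+1}\ge R_l^C$ for $1\le l<s$. Take the blocks in any order, and substitute $k$ distinct elements of $\cZ\cap[R_l,R_l+H]$ for the $l$-th block. Then the value of $P$ is not zero.
\end{proposition}

\begin{proof}
We may fix the order. Suppose that there is a counterexample for each $C=2,3,\dots$, and pass to the ultrapower ${}^*\R$. Below, $c$ denotes various ordinary positive constants. With $R_0=H$, we have $R_l\ge R_{l-1}^c$ for every $c$. The phases of the $l$-th block are $\theta_l+\pi\kappa_{li}$, $1\le i\le k$, where $\theta_l$ is comparable to $R_l$ and $\kappa_{l1},\dots,\kappa_{lk}\in{}^*\Z$ are distinct and $O(H)$. Let $\mathcal O\subset{}^*\R$ be the ring generated by $\Q$, $\pi$ and all the $\kappa_{li}$.

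We show by induction on $l$ that the value of any non-zero polynomial $Q$ over $\mathcal O$ in the first $l$ blocks has modulus at least $R_l^{-c}$ for some $c$. The case $l=s$, $Q=P$ is the desired contradiction. The case $l=0$ is Mahler's theorem.

Let $l\ge1$. Substitute the series $\Psi(\theta+\pi\kappa_{li})$ for the variables of the $l$-th block. The result is a Laurent series in $\theta^{-1}$ whose coefficients are polynomials over $\mathcal O$ in the earlier blocks. By \eqref{shifts} it is not zero. Let $Q_0\theta^e$ be its leading term. By \eqref{mcmahon}, the value of $Q$ is
\[
\theta_l^{\,e}\big(Q_0+O(R_{l-1}^c/R_l)\big).
\]
By induction $|Q_0|$ is at least a fixed negative power of $R_{l-1}$, so it dominates the error. This completes the induction.
\end{proof}

Let $M(k,D)$ be the number of monomials of degree at most $D$ in $k$ variables. Let $P_{k,D}$ be the determinant of the matrix of their values at $M(k,D)$ variable points. This is a non-zero integer polynomial. It vanishes whenever the points are zeros of one non-zero polynomial of degree at most $D$.

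To prove Theorem \ref{arith}, we may assume $H\ge2$, since $j_1>2$. Let $C$ be given by Proposition \ref{separated} for $P_{k,D}$, each point being one block. Put
\begin{equation}\label{scales}
I_q=[H^{C^q},H^{C^{q+1}}),\qquad q\ge0,
\end{equation}
and sort the solutions according to the interval containing $\min_ix_i$. By Proposition \ref{comparable}, with exponent $C+1$, each interval receives a bounded number of solutions. By Proposition \ref{separated}, fewer than $M(k,D)$ intervals with $q\ge1$ of a given parity receive any. This proves Theorem \ref{arith}. \qed

\section*{Proof of Theorem \ref{main}}

Our polynomial relations all come from one observation.

\smallskip
\noindent$(*)$ \emph{Let $\Sigma$ be a product of affine spaces and spheres, each of positive dimension, with $\dim\Sigma<k$. Then any $k$ functions on $\Sigma$ whose squares are polynomials of degree at most two satisfy a non-zero polynomial relation of degree at most $D(k)$.}
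\smallskip

Indeed, the squares have at least $L^k/k!$ monomials of degree at most $L$, and these lie in a space of functions on $\Sigma$ of dimension $O_k(L^{k-1})$.

Call a pair of sets $A,B$ \emph{trivial} if the function $|a-b|$ on $A\times B$ depends only on $a$ or only on $b$. We now classify families of exponentials that are orthogonal to each other.

\begin{theorem}\label{structure}
Let $A,B\subset\R^d$ be finite sets such that every point of $A$ is joined to every point of $B$. Then each of them can be partitioned into at most $C_d$ pieces so that every piece of $A$ forms a trivial pair with every piece of $B$.
\end{theorem}

\begin{proof}
First suppose that $|A|=|B|=t>d$ and that the $t^2$ distances are all different. We show that $t$ is bounded. Among the $(d+1)$-point subsets of $A$ and of $B$, choose one of least diameter $H$; say it is $A'\subset A$. The $H$-neighbourhood of $A'$ is covered by $O(1)$ sets of diameter less than $H$, so it contains $O(1)$ points of $B$. For the remaining $b\in B$, the tuples $(|a-b|)_{a\in A'}$ satisfy the hypotheses of Theorem \ref{arith}, by $(*)$ with $\Sigma=\R^d$. Hence $t<t_d$ for some constant $t_d$.

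Now suppose that the theorem fails, and take examples that need more and more pieces. Let $A,B\subset({}^*\R)^d$ be their ultraproducts. Intersect $A$ and $B$ with the irreducible components of their Zariski closures. This covers each by finitely many sets, cut out by polynomial equations.

Suppose that two of these sets, $A'\subset A$ and $B'\subset B$, form a non-trivial pair, and let $t=t_d$. The $t^2$ functions $|a_i-b_l|^2$ on $(A')^t\times(B')^t$ are then pairwise different. This product is irreducible, so the product of their differences is non-zero at some point. By \L o\'s's theorem, this contradicts the first paragraph. Hence all the pairs are trivial. By \L o\'s's theorem again, almost all of our examples have such coverings, and hence partitions, with a fixed number of pieces. This is a contradiction.
\end{proof}

If $A,B$ is a trivial pair, then for $a,a'\in A$ and $b,b'\in B$,
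\[
2(a-a')\cdot(b-b')=|a-b'|^2+|a'-b|^2-|a-b|^2-|a'-b'|^2=0 .
\]
So the spans of $A-A$ and $B-B$ are orthogonal. Moreover, one of the two sets lies on a sphere, and so it contains no three collinear points. It follows that if $s$ sets, each with at least three points, are pairwise trivial, then at most one of them is collinear and $2s-1\le d$. That is, $s\le p$. Applying Theorem \ref{structure} to each pair of classes and refining the partitions, we obtain the following.

\smallskip
\noindent$(**)$ \emph{For some $t=t(d)$, the graph of joined pairs contains no complete $(p+1)$-partite graph $K_{p+1}(t)$ with classes of size $t$.}
\smallskip

By the Erd\H os--Stone theorem this already gives $E_d(n)=o(n^2)$. For the error term we need two further results from graph theory.

\begin{itemize}
\item \emph{The Erd\H os--Simonovits stability theorem} \cite{Sim}. For fixed $p\ge2$ and $t$, a graph with $n$ vertices, at least $\frac{p-1}{2p}n^2-o(n^2)$ edges and no $K_{p+1}(t)$ can be made $p$-partite by deleting $o(n^2)$ edges.
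\item \emph{Janzer's theorem} \cite{Jan}. For $\ell,t\ge2$, let $\Theta_{\ell,t}$ be the union of $t$ internally disjoint paths with $\ell$ edges and the same two endpoints. Suppose the edges of an $N$-vertex graph are coloured properly, that is, with adjacent edges coloured differently. If there is no copy of $\Theta_{\ell,t}$ with all colours different (a \emph{rainbow} copy), then there are $O_{\ell,t}(N^{1+1/\ell})$ edges.
\end{itemize}

Put $m=d-2p+2$, so that $m=1$ for odd $d$ and $m=2$ for even $d$. If $m=2$, let $\alpha=5/3$. If $m=1$, fix any $\alpha\in(1,2)$. Constants may now depend on $\alpha$.

\begin{proposition}\label{lowdim}
Let $W\subset\R^d$ be a subspace, and let $A,B$ be finite sets, each contained in a translate of $W$. Assume that either
\begin{itemize}
\item[(i)] $\dim W\le m$, or
\item[(ii)] $\dim W=m+1$, and there is a point $o$ such that $|a-o|$ is constant on $A$ and $|b-o|$ is constant on $B$.
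\end{itemize}
Then $A\times B$ contains $O(N^\alpha)$ joined pairs, where $N=|A\cup B|$.
\end{proposition}

\begin{proof}
Write $\bar a$ for the orthogonal projection of $a$ to $W$. It is injective on $A$ and on $B$, and $|a-b|^2-|\bar a-\bar b|^2$ is constant on $A\times B$. In case (i), enlarge $W$ to dimension $m$. In case (ii), take $o=0$. The projections of $A$ and $B$ then lie on two spheres about $0$ in $W$. We may assume that the radii are positive, since otherwise one of the sets is a single point. After cutting $A$ and $B$ into $O(1)$ parts, we may also assume in case (ii) that $\bar a\cdot\bar a'>0$ for all $a,a'\in A$, and likewise for $B$. In both cases $A$ and $B$ lie on $m$-dimensional affine spaces or spheres $\Sigma_A$ and $\Sigma_B$.

\emph{Step 1: separation.} We claim that it suffices to treat the case where, for some $H>0$,
\begin{equation}\label{sep}
\operatorname{diam}A\le H\le\operatorname{dist}(A,B).
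\end{equation}
We use the ring separator argument from computational geometry (see \cite{AbHa}). Let $X=A\cup B$, with $N$ large, and let $c=c(d)>0$ be small. Take a smallest closed ball containing at least $cN$ points of $X$, and let $r>0$ be its radius. The concentric ball of radius $2r$ is covered by $O(1)$ balls of radius $r/2$, so it contains at most $N/2$ points.

For a large integer $L$, cut the region between the two balls into $L$ shells of width $r/L$. One shell contains at most $N/L$ points. Let $X_1$ and $X_2$ be the sets of points on its inner and outer sides. The set $X_1$ is a union of $O_L(1)$ sets of diameter at most $r/L$, each at distance at least $r/L$ from $X_2$. So the case \eqref{sep}, used also with $A$ and $B$ interchanged, bounds the number of pairs between $X_1$ and $X_2$ by $O_L(N^\alpha)$.

Every other pair lies in $X\setminus X_1$ or in $X\setminus X_2$. The sizes $N_1,N_2$ of these sets satisfy
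\[
N_1^\alpha+N_2^\alpha\le(1-c)^{\alpha-1}(1+1/L)N^\alpha .
\]
Fix $L$ so that the coefficient is less than $1$. Induction on $N$ proves the claim.

From now on we assume \eqref{sep}. Removing the points of $B$ within distance $2$ of $A$ loses nothing if $H\le 1$, since $j_1>3$. If $1<H<2$, we first cut $A$ into $O(1)$ parts of diameter at most $1$. So we may also assume $H\ge2$.

\emph{Step 2: the case $m=2$.} Fix distinct $a_1,a_2,a_3\in A$, and put $x_i(b)=|a_i-b|$. We show that these three points have $O(1)$ common neighbours in $B$. An equation $x_i=\text{const}$, or $x_i=x_l$ with $i\ne l$, confines $b\in\Sigma_B$ to a line or a circle. Moreover, for any constants $\beta,\gamma$ and any numbering of the $a_i$, each of the systems
\begin{equation}\label{systems}
\{x_1=\beta,\ x_2=\gamma\},\qquad\{x_1=\beta,\ x_2=x_3\},\qquad\{x_1=x_2=x_3\}
\end{equation}
has at most two solutions in $\Sigma_B$. In case (i), we are intersecting two different lines or circles. In case (ii), each system consists of two independent linear equations for $\bar b$, and a line meets a sphere at most twice. For the middle system, independence holds because $\bar a_2+\bar a_3$ is orthogonal to $\bar a_2-\bar a_3$ but not to $\bar a_1$.

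Suppose that the number of common neighbours can be arbitrarily large. By the pigeonhole principle, there are then arbitrarily large sets of them on which each $x_i$ is constant or injective, and any two $x_i$ agree everywhere or nowhere. Let $k$ be the number of different non-constant functions among the $x_i$. If $k\le1$, one of the systems \eqref{systems} holds, which is impossible. If $k=2$, the points lie on a line or a circle, and if $k=3$ they lie on $\Sigma_B$. Either way, $(*)$ gives a relation between the $k$ functions. Each $k$-tuple of values shares a number with at most $k^2$ others, so a fixed proportion of the tuples form a non-repeating family. By \eqref{sep}, this contradicts Theorem \ref{arith}.

Hence $\sum_{b\in B}\binom{\deg b}3=O(N^3)$. As in the K\H ov\'ari--S\'os--Tur\'an theorem, H\"older's inequality gives $\sum_b\deg b=O(N^{5/3})$.

\emph{Step 3: the case $m=1$.} Colour each edge between $A$ and $B$ by its length. A colour occurs at most twice at each vertex, so each colour class consists of paths and even cycles. Keeping at least half of the edges, we make the colouring proper.

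Consider the paths with $k\ge2$ edges between two given vertices. Their inner vertices range over a fixed product of $k-1$ lines or circles. By $(*)$, their $k$-tuples of lengths satisfy one relation of degree at most $D(k)$.

Fix $\ell\ge2$ with $1+2/\ell\le\alpha$, and put $M=M(2\ell,D(2\ell))$. Split each of the $M$ points in $P_{2\ell,D(2\ell)}$ into $\ell$ blocks of two consecutive variables. Let $C$ be given by Proposition \ref{separated} for these $\ell M$ blocks. With $I_q$ as in \eqref{scales}, let $B^q$ be the set of $b\in B$ with $\operatorname{dist}(b,A)\in I_q$. Let $A^q$ be the set of points of $A$ with a neighbour in $B^q$.

By Proposition \ref{comparable}, the graph between $A^q$ and $B^q$ has no rainbow $\Theta_{\ell,T}$, for some constant $T$. By Janzer's theorem it has $O(N^{1/\ell}(|A^q|+|B^q|))$ edges. It therefore suffices to show that
\begin{equation}\label{sumA}
\sum_q|A^q|=O(N^{1+1/\ell}).
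\end{equation}
We may restrict the sum to $q\ge1$ of one parity.

For each such $q$ and each $a\in A^q$, mark one edge from $a$ to $B^q$. At each $b\in B^q$, group the marked edges into pairs, leaving out at most one. Replace each pair $ab,a'b$ by an edge $aa'$ of colour $q$. We obtain a properly coloured multigraph on $A$ with at least $\frac12(\sum_q|A^q|-N)$ edges.

Its multiplicities are bounded. Indeed, parallel edges $aa'$ come from different points $b$. Since the colouring by lengths is proper, each pair $(|a-b|,|a'-b|)$ has distinct entries and shares a number with at most two other such pairs. So Theorem \ref{arith} applies to a third of them.

Keep one edge from each parallel class. A rainbow $\Theta_{\ell,M}$ in the resulting graph would give $M$ paths with $2\ell$ edges and common endpoints in the original graph. Then $P_{2\ell,D(2\ell)}$ would vanish at their lengths. But the two lengths at each of the $\ell M$ vertices $b$ are distinct, and they exceed $\operatorname{dist}(b,A)$ by at most $H$. These vertices lie in different sets $B^q$, with $q\ge1$ of one parity. This contradicts Proposition \ref{separated}. Janzer's theorem now gives \eqref{sumA}.
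\end{proof}

We can now prove that $E_d(n)\le Cn^\alpha$ for some $C$. For $d=2$ this is Proposition \ref{lowdim} with $W=\R^2$ and $A=B$. So let $p\ge2$, and suppose that no such $C$ exists. For each $C$, take the least $n$ with $E_d(n)>Cn^\alpha$, and a set of $n$ points with $f_d(n)$ edges. We let $C\to\infty$, so that $n\to\infty$. No implied constant below depends on $C$. Every vertex has degree at least
\begin{equation}\label{degree}
f_d(n)-f_d(n-1)\ge(1-1/p)n-1 .
\end{equation}

Partition the points into $V_1,\dots,V_p$ with as few edges inside the parts as possible. By $(**)$ and the stability theorem, there are $o(n^2)$ such edges. Consequently $|V_i|=n/p+o(n)$, and only $o(n^2)$ pairs from different parts are not joined.

Fix a small $\eta=\eta(d)>0$. Call a vertex \emph{bad} if it has at least $\eta n$ neighbours in its own part, and \emph{good} otherwise. By the choice of the partition, a bad vertex has at least $\eta n$ neighbours in every part.

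There are fewer than $L=\lceil2t\eta^{-p}\rceil$ bad vertices, where $t$ is as in $(**)$. Otherwise take $L$ of them. On average, at least $2t$ of these are joined to all entries of a tuple in $V_1\times\dots\times V_p$. So some $t$ of them are joined to all entries of a fixed positive proportion of the tuples. These $t$ vertices then have at least $\eta'n$ common neighbours in each part, with $\eta'>0$ fixed. Choosing $t$ common neighbours at random from each part gives a $K_{p+1}(t)$ with probability $1-o(1)$, contrary to $(**)$.

The bad vertices thus account for $O(n)$ edges. It remains to count the edges between good vertices of one part, say $V_1$. By \eqref{degree}, a good vertex of $V_1$ is joined to all but $\eta n+o(n)$ of the points outside $V_1$. Choose random sets $S_i\subset V_i$, $2\le i\le p$, each of size $3C_d^{\,p}$, with the integer $C_d$ from Theorem \ref{structure}. With probability $1-o(1)$, all pairs from different $S_i$ are joined. If $\eta$ is small, two given good vertices of $V_1$ are joined to all the chosen points with probability at least $3/4$. So we can choose the $S_i$, completely joined to each other, so that the set $A$ of their common neighbours in $V_1$ spans at least half of the edges being counted.

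Apply Theorem \ref{structure} to each pair among $A,S_2,\dots,S_p$, and refine the partitions. We get a partition of $A$ into $O(1)$ pieces, and sets $X_i\subset S_i$ with at least three points each. The $X_i$ form trivial pairs with each other and with every piece of $A$. Let $U_i$ be the span of $X_i-X_i$, and put $W=(U_2\oplus\dots\oplus U_p)^\perp$. Each piece of $A$ lies in a translate of $W$.

If no $X_i$ is collinear, then $\dim W\le d-2(p-1)=m$. Otherwise exactly one $X_i$ is collinear, and $\dim W\le m+1$. No point is equidistant from three collinear points. So in this case the distance from a piece of $A$ to $X_i$ depends only on the point of $X_i$, and any $o\in X_i$ is at constant distance from each piece of $A$. In both cases Proposition \ref{lowdim} applies to any two pieces of $A$, equal or not. Hence $A$ spans $O(n^\alpha)$ edges.

There are at most $\frac{p-1}{2p}n^2$ edges between different parts. We conclude that $E_d(n)=O(n^\alpha)$, which is a contradiction for large $C$. Together with Proposition \ref{lower}, this proves Theorem \ref{main}. \qed

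\end{document}
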